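# Every variety of A-groups is finitely based

Claude

*Autonomous unpublished manuscript*

**Abstract.** A locally finite group is an A-group when all of its Sylow subgroups are abelian. In 1973 Olshanskii asked whether every variety of A-groups has a finite basis of identities (Kourovka Notebook, Problem 4.48). We show that the answer is yes, with no assumption of solubility. In particular, there are only countably many varieties of A-groups.

We derive this from the fact that the finite A-groups of a given exponent are well partially ordered by the section relation. Such groups are built from boundedly many split layers. The induction on the layers rests on a zero–one law for the linear relations that a vector satisfies under random elements of an ultraproduct of A-groups.

## 1. Introduction

A variety of groups is *finitely based* if finitely many identities define it, and *Specht* if all of its subvarieties are finitely based. Oates and Powell [OP] proved that every finite group generates a finitely based variety. Olshanskii [Ol] then found continuum many locally finite soluble varieties, so most of these are not finitely based. See [Dr] for a survey.

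Olshanskii's examples contain non-abelian Sylow subgroups. A locally finite group without such subgroups is called an *A-group*, and he asked whether every variety consisting of A-groups is finitely based. The question is listed as unsolved in the 2026 edition of the Kourovka Notebook [KN, Problem 4.48].

Positive answers were known for varieties generated by a finite group [OP], for metabelian varieties [Coh], and for the subvarieties of $\mathfrak A_p\mathfrak A_q\mathfrak A_r$ with $p,q,r$ distinct primes (see [KoN]). Cossey [Cos] studied the lattice of varieties of A-groups through its critical groups. Two neighbouring problems were recently settled by Gao and Zhou, who constructed an explicit limit variety [GZ] and proved the Specht property in exponent four [ZG]. Neither result covers A-groups.

Let $\mathsf A_e$ be the variety generated by the finite A-groups of exponent dividing $e$. Recall that a *section* of a group is a quotient of a subgroup.

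**Theorem 1.1.** *Let $e$ be a positive integer.*

1. *Every infinite sequence $G_1,G_2,\dots$ of finite A-groups of exponent dividing $e$ has indices $i<j$ such that $G_i$ is a section of $G_j$.*
2. *The variety $\mathsf A_e$ is Specht.*
3. *Every variety of A-groups is finitely based, and there are exactly $\aleph_0$ such varieties.*

The proof combines two ideas.

**(i) Well partial orders.** Like Martins [Ma], who proved that locally finite varieties of bi-Gödel algebras are finitely based, we reduce the Specht property to the absence of infinite antichains among finite structures of bounded rank. He then splits a structure into an upper part and an unbounded collection of simpler pieces. Being well partially ordered appears too weak to pass to such collections, so he carries a stronger property through the induction.

For us the rank is the number of layers of a group. The structures are groups with vectors in a module, and the pieces are components of these vectors with respect to the last layer. The use of linear groups to study product varieties goes back to Higman [Hi].

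**(ii) A zero–one law.** Martins' stronger property is that of being a better partial order. Ours is Theorem 4.1. It says that, after conditioning on finitely many coordinates of a random tuple of group elements, each linear relation holds either always or almost never. The main difficulty is that different pieces of a vector may cancel. Proposition 4.10 shows that, once the pieces are suitably grouped, this has probability zero.

Measures on ultraproducts are used as in [ES]. The centres in Theorem 4.1 are modelled on the kernels of sunflowers, and Lemma 4.4 on canonical bases in stability theory. An analogue of Theorem 1.1(1) for tensors over a finite field appears in [BDR], though we do not use it.

Section 2 fixes conventions on ultraproducts. Section 3 splits A-groups into layers and shows that $\mathsf A_e$ is finitely based. Section 4 proves the zero–one law, and Section 5 deduces Theorem 1.1.

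## 2. Pseudofinite probability

An object is *pseudofinite* if it is an ultraproduct of finite objects; finite objects are included. A subset, function or module is *internal* if it is an ultraproduct of subsets, functions or modules. Constructions on finite objects, such as sums, averages and connected components, are applied to internal objects factor by factor. The word *finite* always has its usual meaning.

The normalised counting measures induce the Loeb measure $\Pr$. A set is *positive* if it has positive measure. We use the following standard facts (see [ES]).

- Every measurable set differs from an internal set by a null set, and Fubini's theorem holds.
- (*Saturation.*) A countable family of internal sets with the finite intersection property has nonempty intersection.
- Every family of measurable sets has a countable subfamily whose union contains each member up to a null set.

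An ultraproduct $\prod_{\mathcal U}G_t$ of pseudofinite objects is pseudofinite, and $\Pr(\prod_{\mathcal U}Y_t)=\lim_{\mathcal U}\Pr(Y_t)$ for internal $Y_t$. A property holds for *most* $t$ if it holds on a member of $\mathcal U$. We write $G^{\mathcal U}$ and $Y^{\mathcal U}$ for ultrapowers, and regard $G$ as a subset of $G^{\mathcal U}$.

## 3. A-groups and towers

Fix $e$, and let $l$ be the number of its prime divisors. In this section A-groups are finite and have exponent dividing $e$.

An A-group $G$ satisfies $G'\cap Z(G)=1$, and if it is soluble then $G^{(l)}=1$ ([Ta], [Hu, VI.14]). Every non-abelian simple A-group is $J_1$ or $\mathrm{PSL}_2(q)$ with $q$ even or $q\equiv\pm3\pmod 8$ [Wa, Br]. So those of exponent dividing $e$ form a finite set $\mathcal S$. Their nontrivial perfect subgroups are simple ([Hu, II.8.27], [Ja]).

**Lemma 3.1.** *Let $G$ be an A-group.*

1. *If $N\trianglelefteq G$ is a direct power of $S\in\mathcal S$, then $|G:NC_G(N)|$ is coprime to $|S|$.*
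2. *The group $G^{(l)}$ is perfect. If $G$ has trivial soluble radical, then $G^{(l)}$ is a direct product of members of $\mathcal S$.*

*Proof.* (1) Let $p$ be a prime dividing $|S|$. A $p$-element of $G$ centralises a Sylow $p$-subgroup of $N$, so it normalises every factor. If it induces a non-inner automorphism on a factor, we obtain an almost simple A-group $S.p$. This is either $\mathrm{PGL}_2(q)$ with $q$ odd, or an extension by a field automorphism of order $p$.

The first has non-abelian Sylow $2$-subgroups. In the second, the centraliser $\mathrm{PSL}_2(q^{1/p})$ of that automorphism contains no Sylow $p$-subgroup of $S$. So both are impossible.

(2) The first claim holds because soluble quotients of $G$ have derived length at most $l$. If the radical is trivial, (1) shows that the socle has odd index. The quotient by the socle is then soluble [FT]. ∎

**Definition 3.2.** The trivial group is a *tower* of length $0$. A tower of length $s+1$ is an A-group $N\rtimes H$, where $H$ is a tower of length $s$ and either

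- $N$ is abelian, or
- $N$ is a direct power of some $S\in\mathcal S$, on which $H$ acts as a group of order coprime to $|S|$.

The successive groups $N$ are the *layers*. The *shape* of a tower lists, for each layer, the word "abelian" or the group $S$.

**Lemma 3.3.** *Every A-group is a tower of length at most $2l+|\mathcal S|$.*

*Proof.* We first give a splitting criterion. Suppose that $N\le L'$, where $N$ and $L$ are normal in $G$, the group $N$ is abelian, and $L/N$ is abelian or a direct product of members of $\mathcal S$. We claim that $N$ has a complement in $G$.

Let $A$ be the $p$-part of $N$, let $C=C_G(A)$, and let $B$ be the $p$-part of $C/C'$. Then $A$ embeds in $B$. Since $G/C$ is a $p'$-group, $B=[B,L]\times C_B(L)$.

The subgroup $[B,L]=[B,L,L]$ lies in the image of $C\cap L$. It therefore lies in $A$, because either $L'=N$ or $(C\cap L)/N$ is perfect. Also $A=[A,L]$, since $L'\cap Z(L)=1$. So $A=[B,L]$ is a retract of $C$, and hence of a Sylow $p$-subgroup of $G$. Gaschütz's theorem [Hu, I.17.4] proves the claim.

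Now let $R$ be the soluble radical of $P=G^{(l)}$.

- If $R$ is non-abelian, take for $L$ and $N$ the last two nontrivial terms of its derived series.
- If $R$ is abelian and nontrivial, take $L=P$ and $N=R$.
- If $R=1\ne P$, let $N$ be the product of the simple factors of $P$ of one isomorphism type. Lemma 3.1 and the Schur–Zassenhaus theorem give a complement that contains $C_G(N)$ and acts coprimely.
- If $P=1$, use the derived series of $G$ as in the first case. An abelian group is a single layer.

Repeating this with the complement $G/N$ gives the bound. ∎

**Proposition 3.4.** *The variety $\mathsf A_e$ is locally finite and finitely based, and its finite members are A-groups.*

*Proof.* Let $d_l$ be the $l$-th derived word, and let $\mathsf C$ be the variety generated by $\mathcal S$. It is locally finite, and finitely based by [OP]. Choose $w$ such that every element of a member of $\mathcal S$ is a product of $w$ values of $d_l$.

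Let $\mathsf V$ be generated by the A-groups with trivial soluble radical, and let $F$ be a free group of $\mathsf V$ of finite rank. Then $F^{(l)}\in\mathsf C$, so $F$ is finite and is an A-group. The perfect group $F^{(l)}$ is a subdirect product of members of $\mathcal S$, hence a direct product of such groups. Therefore $\mathsf V$ satisfies the following finite set $W$ of laws:

- the law $x^e=1$;
- a law rewriting a product of $w+1$ values of $d_l$ as a product of $w$ values;
- a basis of $\mathsf C$, evaluated at products of $w$ values of $d_l$.

A group $G$ satisfying $W$ has $G^{(l)}\in\mathsf C$, so it is locally finite.

In an A-group, all values of the words in $W$ lie in the soluble radical. So $\mathsf A_e$ satisfies $x^e=1$ and the laws $d_l(w_1,\dots,w_{2^l})=1$, where the $w_i\in W$ are written in disjoint variables. In any group satisfying these laws, the verbal subgroup $W(G)$ is generated by a normal subset on which $d_l$ vanishes. Hence $W(G)$ is soluble, and $G$ is locally finite.

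In particular $\mathsf A_e$ is locally finite. Its finite members are therefore sections of finite products of A-groups, so they are A-groups. Finitely many further laws force all $2$-generator subgroups to lie in $\mathsf A_e$, and hence all Sylow subgroups to be abelian. Together these laws define $\mathsf A_e$. ∎

## 4. A zero–one law for towers

Fix a prime $\ell\nmid e$. For each maximal prime power $q^a$ dividing $e\ell$, let $k_q$ be the Galois ring over $\mathbb Z/q^a$ generated by a primitive root of unity whose order is the $q'$-part of $e$. Put $k=\prod_qk_q$.

A *module* for a finite group $G$ is a finite right $kG$-module on whose $q$-part the Sylow $q$-subgroups act trivially, for every $q$. From now on $G$ is an ultraproduct of towers of one shape, and modules are internal.

The letter $F$ ranges over the free groups of $\mathsf A_e$ of finite rank, which are finite. If $F$ has rank $m$, then $\mathrm{Hom}(F,G)=G^m$ is a probability space. For a tuple $v\in V^d$ and $r\in(kF)^d$, put
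$$v\alpha(r)=\sum_jv_j\alpha(r_j),\qquad \mathrm{Rel}(v,\alpha)=\{r: v\alpha(r)=0\}.$$
If $r\in\mathrm{Rel}(v,\alpha)$, we say that the relation $r$ *holds* for $v$ at $\alpha$.

A *coordinate* of a layer $N$ is an internal homomorphism $N\to\mathbb Z/e$ if $N$ is abelian, and an internal epimorphism $N\to S$ otherwise. It is evaluated on $\gamma\in G$ through the component of $\gamma$ in that layer.

A *chart* $\delta$ is a finite tuple of coordinates. The *pattern* $\delta(\alpha)$ is the function $\delta\circ\alpha$ on $F$. The nonempty fibres of $\alpha\mapsto\delta(\alpha)$ are the *cells* of $\delta$.

A chart is a *base* for $v$ if, for every $F$, each relation holds for $v$ either everywhere or almost nowhere on each cell. A vector $y$ is an *atom* of $v$ if $\Pr[v\alpha(r)=y]>0$ for some $F$ and $r$. The atoms form a group, as one sees by using disjoint variables.

**Theorem 4.1.** *Let $V$ be a module for $G$, and let $v\in V^d$.*

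**(Z)** *The tuple $v$ has a base.*

**(T)** *Suppose that $G,V,v$ and a chart $\delta$ are ultraproducts of pseudofinite $G_t,V_t,v_t,\delta_t$. Then, for most $t$, the following holds: for every $F$ and $\alpha\colon F\to G_t$ there is $\alpha'\colon F\to G$ with*
$$\delta(\alpha')=\delta_t(\alpha)\quad\text{and}\quad\mathrm{Rel}(v,\alpha')\subseteq\mathrm{Rel}(v_t,\alpha).$$

**(C)** *Every family $(x_t)$ in $V^d$, with an ultrafilter $\mathcal U$ on its indices, has a* centre*: a tuple $x_0\in V^d$ such that, for all $t$, $F$ and $r$,*
$$\lim_{t'\to\mathcal U}\Pr\big[x_{t'}\alpha(r)=x_t\alpha(r)\ne x_0\alpha(r)\big]=0.$$

**(F)** *The tuple $v$ has only finitely many atoms.*

**(R)** *Let $w\in V$, and let $\eta\in k$ be a unit whose $q$-component has $q'$-order for every $q$. There is a chart with the following property. Let $C$ be a cell, let $h\in F$, and write $\gamma=\alpha(h)$ and $\gamma'=\alpha'(h)$. If*
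$$w(\gamma'-\gamma)(\eta\gamma-1)=0\tag{1}$$
*for a positive set of $(\alpha',\alpha)\in C\times C$, then $w\gamma$ is constant on $C$.*

Properties (Z) and (R) persist when the chart is enlarged.

**Remark 4.2.** In (C), let $\mu=[x_t]-x_0\in(V^{\mathcal U})^d$. Let $f\colon\mathrm{Hom}(F,G)\times\Omega\to V$ be internal, for some internal set $\Omega$. Then, almost everywhere in the ultrapower,
$$\mu\alpha(r)=f(\alpha,z)\quad\Longrightarrow\quad\mu\alpha(r)=0.$$
Indeed, let $E_t$ be the event $(x_t-x_0)\alpha(r)=f(\alpha,z)\ne0$, and let $\varphi$ be the weak limit in $L^2$ of its indicator. Then $\|\varphi\|^2=\lim_t\lim_{t'}\Pr(E_t\cap E_{t'})=0$. We say that $\mu$ *escapes* the functions defined over $G$.

We prove Theorem 4.1 by induction on the length of $G$. For the trivial group only (C) needs comment. Consider those $r\in k^d$ for which $x_tr$ takes one value for most $t$. There are finitely many, so some $x_t$ takes all of these values, and it is a centre.

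For the rest of the section, let $G=N\rtimes H$ and assume the theorem for all shorter towers. Each lemma below applies equally to the ultrapowers of $G$. Write $\gamma=\nu(\gamma)\bar\gamma$ with $\nu(\gamma)\in N$ and $\bar\gamma\in H$, and write $\bar\alpha$ for the projection of $\alpha$ to $H$.

### Coordinates

The group $H$ acts on the coordinates of $N$ by $(\omega h)(n)=\omega(hnh^{-1})$. We regard coordinates as vectors in an $H$-module. If $N$ is abelian, this is $\mathrm{Hom}(N,\mathbb Z/e)\otimes k$, which is a module in our sense because Sylow subgroups are abelian. Otherwise it is the permutation $k_\ell$-module on the coordinates, and we close tuples of coordinates under $\mathrm{Aut}(S)$.

We have $\omega(\nu(\gamma\gamma'))=\omega(\nu(\gamma))\cdot(\omega\bar\gamma)(\nu(\gamma'))$. So the pattern of a tuple $\omega$ carries the same information as the values
$$(\omega_j\bar\alpha(g))(\nu(\alpha(x))),\qquad g\in F,\ x\text{ a free generator}.$$
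Given $\bar\alpha$, the pattern is therefore uniformly distributed on a set of *admissible* patterns. This set depends only on $\mathrm{Rel}(\omega,\bar\alpha)$, and grows when $\mathrm{Rel}(\omega,\bar\alpha)$ shrinks.

**Lemma 4.3.** *Every cell is positive. Moreover, (T) holds for charts of $G$ and tuples in $H$-modules.*

*Proof.* Let $\omega$ list the coordinates of $N$ in the chart. Add a base for $\omega$ to the remaining coordinates. The resulting cell of $\bar\alpha$ is positive by induction, and $\omega(\alpha)$ is admissible almost everywhere on it. For the second claim, apply (T) in $H$ to the tuple $(v,\omega)$. ∎

**Lemma 4.4.** *For every chart $\varepsilon$ of $G^{\mathcal U}$ there is a chart $\delta$ of $G$ with the following property. Let $C_1,C_2$ be $\delta$-cells, and let $D_j$ be an $\varepsilon$-cell meeting $C_j^{\mathcal U}$. If $Y\subseteq C_1\times C_2$ is internal and positive, then $Y^{\mathcal U}\cap(D_1\times D_2)$ is positive.*

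The same statement for a single factor follows by taking squares.

*Proof.* We use induction on the length. Let $\omega$ list the coordinates of $N^{\mathcal U}$ in $\varepsilon$.

If $N$ is abelian, let $\omega_0$ be a centre of $\omega$ and put $\mu=\omega-\omega_0$. We need only relations with integer coefficients here. So, after applying a retraction $k\to\mathbb Z/e\ell$, we may assume that $\omega_0$ consists of coordinates. If $N$ is non-abelian, let $\omega_0$ list the entries of $\omega$ that come from $G$, and let $\mu$ list the others.

Let $\bar\varepsilon$ consist of the remaining coordinates of $\varepsilon$ and a base for $\mu$. Induction gives a chart $\bar\delta$ of $H$. Put $\delta=(\bar\delta,\omega_0)$.

Pick $\alpha_j\in D_j\cap C_j^{\mathcal U}$, and let $\bar D_j$ be the $\bar\varepsilon$-cell of $\bar\alpha_j$. By induction, there is a positive set of $\beta\in\bar D_1\times\bar D_2$ over which the fibre of $Y^{\mathcal U}$ has measure at least $\Pr(Y)/2$. Over almost every such $\beta$, the patterns $\mu(\alpha_1)$ and $\mu(\alpha_2)$ are admissible. It remains to show that the event $A$ that they are attained is independent of that fibre.

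The event $A$ depends on a bounded number $M$ of coordinates. Fix $\kappa>0$. For each fibre $Y_\beta$ of $Y$, keep adding $M$ coordinates as long as this raises the squared norm of the conditional expectation of $Y_\beta$ by $\kappa^2$. We obtain a bounded set $\Lambda(\beta)$ of coordinates, defined over $G$. Any event depending on $M$ coordinates independent of $\Lambda(\beta)$ has covariance at most $\kappa$ with $Y_\beta$ in absolute value.

Almost surely, the translates of $\mu$ are independent of $\Lambda(\beta)$. For abelian $N$, the two sets generate subgroups with trivial intersection, by Remark 4.2. For non-abelian $N$, each $\beta$ sends only boundedly many simple factors to those of $\Lambda(\beta)$. So only finitely many factors have this property with probability above a given bound, and the factors of $\mu$ have it with probability zero. Now let $\kappa\to0$. ∎

### Types and clusters

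Until further notice, $V$ is a module over a single ring $k_q$. Then $N$ acts as a $q'$-group, and $V=\bigoplus_\theta V_\theta$ is the sum of its isotypic components. We call the irreducible representations $\theta$ *types*. For a set $P$ of types, $v_P$ denotes the corresponding component of $v$.

If $N$ is non-abelian and $q\nmid|S|$, we call the simple factors of $N$ *sites*. A type is then a tensor product $\bigotimes_i\theta_i$, and $\operatorname{supp}\theta$ is the set of sites at which $\theta_i$ is nontrivial. In all other cases there are no sites and supports are empty. If $q$ divides $|S|$, there is only the trivial type.

We also regard types as vectors in an $H$-module. For abelian $N$, types are coordinates. Otherwise we identify $\theta$ with $\sum_{i\in\operatorname{supp}\theta}(i,\theta_i)$ in a permutation $k_\ell$-module. In both cases, every internal normal subgroup $N_0$ of finite index in $N$ determines a finite subgroup $K$ of this module such that
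$$\theta,\theta'\text{ lie over the same type of }N_0\iff\theta-\theta'\in K.\tag{2}$$

The *cluster* of $\theta$ is the set of $\theta'$ such that $\Pr[\theta\bar\alpha(h)=\theta']>0$ for some $F$ and $h\in F$. Clusters partition the types and are permuted by $H$. They are finite, by (F) for $H$.

**Lemma 4.5.** *Suppose there are sites. Let $y_1,\dots,y_m\in V_\theta$ and $\gamma_1,\dots,\gamma_m\in G$. Call $j,j'$ equivalent if the maps $u\mapsto u^{\gamma_j}$ and $u\mapsto u^{\gamma_{j'}}$ on $N$ agree at all but finitely many sites of $\operatorname{supp}\theta$. Then, for almost every $u\in N$ with $\sum_jy_ju^{\gamma_j}=0$, the sum over each equivalence class vanishes. The latter condition depends on only finitely many sites of $u$.*

*Proof.* The $\gamma_j$ generate a finite group, whose orbits on the sites have bounded size. Discard finitely many orbits, so that equivalent indices agree at all remaining sites of the support. Split the remaining orbits into $m$ internal sets, in each of which any two inequivalent indices disagree at infinitely many sites of the support.

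Fix $u$ on the discarded orbits, and let $u_1,\dots,u_m$ be its other parts. The sum becomes
$$\sum_Jx_J(u_1\cdots u_m)^{\gamma_J},$$
where $\gamma_J$ represents the class $J$, and $x_J=0$ exactly when the sum over $J$ vanishes. We prove by induction on $s\ge1$ that such a sum, with $s$ nonzero terms and at least $s$ random parts, is almost never zero. The case $s=1$ is clear.

Suppose that the sum vanishes with positive probability. By Cauchy–Schwarz, there is a positive set of pairs $(u_1,u_1')$ for which both equations hold on a common positive set of $(u_2,\dots,u_m)$. Fix a nonzero term $J_0$, and put $z_J(u_1)=u_1^{\gamma_J}(u_1^{\gamma_{J_0}})^{-1}$. Eliminating $J_0$ gives a shorter sum with coefficients $x_J(z_J(u_1)-z_J(u_1'))$, and these vanish by induction. So, for another nonzero term $J$, the element $z=z_J(u_1)$ lies with positive probability in a fixed coset of the stabiliser $T$ of $x_J$ in $N$.

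The group $T$ contains no site $i$ of the support. Let $T_i$ be the kernel of its projection to $i$. If that projection is not onto, put $i'=i$. If it is onto, then $T\cap i=1$, so the other kernels $T_{i'}$ intersect trivially. They cannot all project onto $i$, since then so would their iterated commutator. Hence $T_{i'}\le T_i$ for some $i'\ne i$, and comparing indices gives $T_{i'}=T_i$. In both cases, the projection of $T$ to the sites $i,i'$ does not contain $i$.

We can choose infinitely many such pairs, meeting disjoint sets of orbits, with $z$ not identically trivial at $i$. The values of $z$ include $1$ and generate a normal subgroup of $N$, which contains $i$. So each pair imposes on $z$ a condition that fails with probability bounded away from zero. These conditions are independent, a contradiction. ∎

**Lemma 4.6.** *For almost every $\alpha$ with $v\alpha(r)=0$, there is an internal normal subgroup $N_0$ of finite index in $N$ such that $vu\,\alpha(r)=0$ for all $u\in N_0$.*

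*Proof.* Conjugating $\alpha$ by $N$ preserves the measure. So it suffices to fix $\alpha$, put $Z=\{u:vu\,\alpha(r)=0\}$, and find $N_0$ each of whose cosets lies in $Z$ or meets it in a null set.

Write $Z=\bigcap_\theta Z_\theta$, where $Z_\theta$ says that the $\theta$-component vanishes. Let $\mathcal U$ be an ultrafilter on the types. The set $\prod_{\mathcal U}Z_\theta$ contains, with null difference, a union $Z'$ of cosets of an internal normal subgroup $N'$ of finite index in $N^{\mathcal U}$. Without sites this is clear, since only finitely many characters occur in one component. With sites it is Lemma 4.5.

Let $N_{\mathcal U}\le N$ be the common kernel of those complex irreducible representations of $N^{\mathcal U}/N'$ that come from $N$. By Bessel's inequality, $Z^{\mathcal U}$ is orthogonal to the matrix coefficients of the others. So $Z^{\mathcal U}$ is equidistributed among the $N'$-cosets within each coset of $(N_{\mathcal U})^{\mathcal U}$. It follows that each coset of $N_{\mathcal U}$ either meets $Z$ in a null set or lies in $Z_\theta$ for most $\theta$.

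By compactness of the space of ultrafilters, finitely many of the resulting sets of types cover all types. Let $N_0$ be the intersection of the corresponding subgroups $N_{\mathcal U}$. ∎

### Blocks

An element of $G$ *moves* a site if it does not centralise it. By coprimality, $\gamma$ centralises a site exactly when both $\nu(\gamma)$ and $\bar\gamma$ do. A site $i$ is *dominated* for $\theta$ if, for every $h$ and almost every $\alpha$, whenever $\alpha(h)$ moves $i$ it moves infinitely many sites of $\operatorname{supp}\theta$.

**Lemma 4.7.** *The set $X$ of dominated sites of $\operatorname{supp}\theta$ is cofinite in $\operatorname{supp}\theta$. There is a chart such that, on each cell and for each $h$, the element $\alpha(h)$ either centralises $X$ everywhere or moves infinitely many sites of $X$ almost everywhere.*

*Proof.* Call $i$ *$\delta$-dominated* if, whenever $\alpha(h)$ moves $i$ somewhere on a $\delta$-cell $C$, it moves infinitely many sites of the support almost everywhere on $C$. Such a site is dominated. Conversely, a dominated site is $\delta$-dominated once $\delta$ contains its coordinates and a base for them.

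Let $\mathcal U$ be a nonprincipal ultrafilter on the support, and let $i^*$ be the corresponding site of $N^{\mathcal U}$. Let $\varepsilon$ consist of its coordinates and a base for them, and take $\delta$ from Lemma 4.4.

By Lemma 4.3, the following holds for most $i$: if $\alpha(h)$ moves $i$ somewhere on $C$, then it moves $i^*$ somewhere on $C^{\mathcal U}$. It then moves $i^*$ almost everywhere on an $\varepsilon$-cell meeting $C^{\mathcal U}$.

Let $Y\subseteq C$ be the set on which at most $m$ sites of the support are moved. The probabilities $\Pr[\alpha\in Y,\ \alpha(h)\text{ moves }j]$ sum to at most $m$, so $i^*$ is moved almost nowhere on $Y^{\mathcal U}$. By Lemma 4.4, $Y$ is null. Thus most $i$ are $\delta$-dominated.

By compactness, one chart works for all but finitely many sites of the support. Enlarge it to deal with the remaining dominated ones. ∎

At each site, choose internally a complete set of orthogonal primitive idempotents of its group ring. A *weight* $\omega$ is an internal choice of one of these idempotents at every site. Then $V=\bigoplus_\omega V_\omega$, and each weight has a type. If there are no sites, weights are just types.

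Two weights lie in the same *block* if their types lie in one cluster and they differ at only finitely many sites, none of them dominated. Blocks are finite by Lemma 4.7. Without sites, blocks are clusters.

The block relation is an increasing union of internal relations. To obtain the $m$-th one, use words in $m$ variables, replace "positive" by "at least $1/m$", and replace "finitely many" by "at most $m$". Call its internal connected components *$m$-blocks*. They are defined uniformly in the finite factors, so they commute with ultraproducts. Every block is an $m$-block for all large $m$. By saturation,
$$\text{if }v\alpha(r)\ne0,\text{ then some weight has }v_b\alpha(r)\ne0\text{ for each of its }m\text{-blocks }b.\tag{3}$$

We attach the following data to a block $b$, whose types lie in a cluster $\Gamma$.

- $X$ is the set of dominated sites in the support of any of its weights.
- $G_b$ is the centraliser of $X$ in $G$, and $N_b=N\cap G_b$.
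- $W$ is the sum of the $V_\theta$ with $\theta\in\Gamma$ whose support differs from $X$ in finitely many sites.
- $Q$ is the image of $N_b$ in $\mathrm{Aut}(W)$. It is a finite group.
- $\tilde v=(v_bn)_{n\in Q}$ is regarded as a tuple in the $H$-module $V$.

For $\gamma\in G_b$ we have
$$v_b\gamma=\tilde v(\nu(\gamma))\,\bar\gamma.\tag{4}$$
For $J\subseteq F$, let $r_J$ be the part of $r$ supported on $J$.

**Lemma 4.8.** *Suppose that $v=v_\Gamma$. For almost every $\alpha$ with $v\alpha(r)=0$, we have $v_b\alpha(r_J)=0$ for every right coset $J$ of $\alpha^{-1}(G_b)$ in $F$.*

*Proof.* Without sites there is nothing to prove. Otherwise, $v\alpha(r)$ is a sum of terms indexed by $(\theta,g)\in\Gamma\times F$. Put $(\theta,g)$ and $(\theta',g')$ in one class if $\theta\bar\alpha(g)=\theta'\bar\alpha(g')$ and $\alpha(gg'^{-1})$ moves only finitely many sites of $\operatorname{supp}\theta$. Applying Lemma 4.5 to the $N$-conjugates of $\alpha$ shows that, almost everywhere, the sum over each class vanishes.

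By Lemma 4.7, within a class the elements $\alpha(gg'^{-1})$ almost surely centralise every dominated site in the supports involved. So the types in the class agree at these sites, and the class sum splits according to the idempotents chosen there. Each part is the contribution of a single block. A class that contributes to $b$ lies within one coset $J$, and summing over these classes gives the claim. ∎

**Lemma 4.9.** *Properties (Z) and (T) hold for $v_b$.*

*Proof.* Let $\varepsilon$ contain the chart of Lemma 4.7, coordinates that determine the map $N_b\to Q$, and a base for $\tilde v$. On an $\varepsilon$-cell, let $F_b$ be the subgroup of those $h$ with $\alpha(h)\in G_b$ throughout the cell. Then $\alpha^{-1}(G_b)=F_b$ almost everywhere on the cell.

For each coset $J=F_bg$, equation (4) rewrites $v_b\alpha(r_Jg^{-1})$ as $\tilde v\bar\alpha(\rho_J)$, where $\rho_J$ depends only on $r$ and the cell. If $r$ holds on a positive part of the cell, then so does each $\rho_J$, by Lemma 4.8. Then the $\rho_J$, and hence $r$, hold on the whole cell. This proves (Z).

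For (T), we may assume that the chart contains $\varepsilon$. For most $t$, every $\alpha\colon F\to G_t$ has the pattern of a cell of $G$ and satisfies all relations of $\tilde v$ that hold on that cell, by Lemma 4.3.

Also, for most $t$, the group $\alpha(F_b)$ always centralises $X_t$. Otherwise choose an offending site $i_t\in X_t$, and apply Lemma 4.3 with the coordinates of $[i_t]\in X$ added. Some element of $F_b$ would then move this site somewhere on the cell, which is impossible.

So every relation of $v_b$ that holds on the cell also holds at $\alpha$. Almost any point of the cell will serve as $\alpha'$. ∎

### Blocks do not cancel

**Proposition 4.10.** *The conclusion of Lemma 4.8 holds for every tuple $v$. In particular, for each block $b$, almost every $\alpha$ with $v\alpha(r)=0$ has $v_b\alpha(r)=0$.*

*Proof.* It suffices to show that $v\alpha(r)=0$ implies $v_\Gamma\alpha(r)=0$ almost everywhere, for each cluster $\Gamma$. Suppose that this fails on a positive internal set $Y$. By Lemma 4.6 and (2), we may assume that there are subgroups $K(\alpha)$ of bounded size, depending internally on $\alpha\in Y$, such that $r$ holds at $\alpha$ for the component of $v$ on each coset of $K(\alpha)$.

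A *configuration* consists of:

- an ultrapower $G^{\mathcal U}$ and a cluster $(\theta_a)$ in it;
- a centre $(\theta_a^0)$ of this tuple over $G$, with $\mu_a=\theta_a-\theta_a^0$;
- a nonempty *part* $P=\{\theta_a:\mu_a=\mu\}$;
- a subgroup $\Sigma\le F$ for which the following set is positive:
$$E=\{\alpha\in Y^{\mathcal U}: v_P\alpha(r)\ne0\text{ and the stabiliser of }\mu\text{ under }\bar\alpha\text{ is }\Sigma\}.$$

Configurations exist: take $\mathcal U$ principal, $P=\Gamma$, $\mu=0$ and $\Sigma=F$. Choose one with $|\Sigma|$ minimal.

*Step 1: a translate of $P$ must cancel it.* Let $K'(\alpha)$ be the $\bar\alpha(F)$-submodule generated by $K(\alpha)$ and the $\theta_a^0$. It has bounded size and is defined over $G$. By Remark 4.2, for almost every $\alpha\in E$ the coset $\mu+K'(\alpha)$ meets the invariant set $P\bar\alpha(F)$ exactly in $P\bar\alpha(\Sigma)$. So $r$ holds for the component of $v$ on $P\bar\alpha(\Sigma)$.

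If $g\in\Sigma$ and $\bar\alpha(g)$ preserves the cluster, then it preserves $P$, again by Remark 4.2. Hence distinct sets $P\bar\alpha(g)$ with $g\in\Sigma$ lie in distinct clusters. Since $v_P\alpha(r)\ne0$, there are $g\in\Sigma$ and a positive internal set $E'\subseteq E$ on which
$$\bar\alpha(g)\text{ does not preserve the cluster,}\qquad v_{P\bar\alpha(g)}\,\alpha(r)\ne0.$$

*Step 2: this translate gives a new configuration.* Let $\mathcal V$ be an ultrafilter on $E'$ containing no null set. Then $G^*=(G^{\mathcal U})^{\mathcal V}$ is an ultrapower of $G$. Let $\alpha'\colon F\to G^*$ be given by the identity map of $E'$, and put $\gamma'=\bar\alpha'(g)$. Choose a centre $(\theta_a^1)$ over $G$ of the cluster $(\theta_a\gamma')$, and put $\mu_a'=\theta_a\gamma'-\theta_a^1$.

The point $\alpha'$ avoids the exceptional sets of Remark 4.2 for $(\mu_a)$. Hence $\mu_a'=\mu_{a'}'$ implies $\mu_a=\mu_{a'}$. So $P\gamma'$ is a union of new parts, and one of them, $P'$, has $v_{P'}\alpha'(r)\ne0$. Choose $\theta\in P$ with $\theta\gamma'\in P'$, and write $\mu'=\theta\gamma'-\theta^1$ for the corresponding vector. For the same reason, an element of $F$ that fixes $\mu'$ at $\alpha'$ also fixes $\mu\gamma'=\mu$. It therefore lies in $\Sigma$.

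By (3), some block $b$ has $(v_{P'})_b\,\alpha'(r)\ne0$. Let $\varepsilon_1$ be a chart of $H^{\mathcal U}$ that is a base for $(\theta,\theta^1)$ and satisfies (R) for $\theta$ with $\eta=1$. Let $D$ be the cell of $\alpha'$ in a chart of $G^*$ that contains $\varepsilon_1$ and bases for $\mu'$ and $(v_{P'})_b$.

Almost everywhere on $D$ we have $v_{P'}\alpha(r)\ne0$, by Lemma 4.8. Almost everywhere on $D$, the stabiliser of $\mu'$ is a fixed subgroup $\Sigma'\le\Sigma$. Every cell of $G$ whose ultrapower contains $\alpha'$ meets $Y$ in a positive set. So Lemma 4.4 shows that $D$ meets the ultrapower of $Y$ in a positive set. We have found a configuration, and minimality gives $\Sigma'=\Sigma$.

*Step 3: rigidity.* Put $\gamma=\bar\alpha(g)$. Since $g\in\Sigma'$, everywhere on $D$ we have
$$(\theta\gamma'-\theta^1)(\gamma-1)=0.$$
Let $C_1$ be the $\varepsilon_1$-cell that contains most points of $E'$. Taking $\alpha=\alpha'$ shows that $(\theta\gamma-\theta^1)(\gamma-1)=0$ on a positive part of $C_1$, and hence on all of $C_1$. Subtracting gives
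$$\theta(\gamma'-\gamma)(\gamma-1)=0\quad\text{on }D.$$
The cell $D$ is positive and $\mathcal V$ contains no null set. By Fubini's theorem, the last identity holds on a positive subset of $C_1\times C_1$. By (R), $\theta\gamma$ is constant on $C_1$, so it lies in the cluster of $\theta$. This contradicts the choice of $E'$. ∎

### Completing the induction

**Lemma 4.11.** *For every $v$ there are a chart $\delta$ and finitely many blocks $b_i$ in ultrapowers $G^{\mathcal U_i}$ with the following property. Let $Y$ be a positive internal subset of a $\delta$-cell $C$. If $r$ holds for each $v_{b_i}$ almost everywhere on $Y^{\mathcal U_i}$, then $r$ holds for $v$ on all of $C$.*

*Consequently, if $r$ holds almost everywhere on a measurable set for each $v_b$, where $b$ ranges over the blocks of $G$, then it holds almost everywhere on that set for $v$.*

*Proof.* An ultrafilter $\mathcal U$ on the weights defines a weight of $G^{\mathcal U}$. Its block $b$ is an $m$-block for some $m$, so it is the ultraproduct of the $m$-blocks $b(\omega)$ of the weights $\omega$ of $G$. Take a base for $v_b$, and let $\delta_{\mathcal U}$ be given by Lemma 4.4.

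By Lemma 4.9, most $\omega$ have the following property: if $r$ fails for $v_{b(\omega)}$ somewhere on a $\delta_{\mathcal U}$-cell, then it fails for $v_b$ somewhere on the ultrapower of that cell. By Lemma 4.4, it then fails on a positive part of $Y^{\mathcal U}$ for every positive internal $Y$ in the cell.

Finitely many of these sets of weights cover all weights. Let $\delta$ be the union of the corresponding charts. The first claim now follows from (3).

For the second claim, let $b_i^+$ be the $\mathcal U_i$-ultraproduct of the blocks of the weights $\omega$. It contains $b_i$. If the hypothesis holds on $Y$, then $r$ holds for $v_{b_i^+}$ almost everywhere on $Y^{\mathcal U_i}$. By Proposition 4.10, the same is true for $v_{b_i}$, and the first claim applies. ∎

*Proof of Theorem 4.1.* Properties (Z), (C), (F) and (R) can be checked on each primary part of $V$ separately.

**(Z)** The chart of Lemma 4.11 is a base, by Proposition 4.10.

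**(T)** We may assume that $\delta$ is a base for $v$. By Lemma 4.3, for most $t$ every pattern of $G_t$ occurs in $G$. Suppose that (T) fails. Then, for most $t$, there are $\alpha_t$ and $r_t$ with $v_t\alpha_t(r_t)\ne0$, although $r_t$ holds for $v$ on the cell with pattern $\delta_t(\alpha_t)$. We may assume that the failure occurs in one fixed primary part.

Choose weights $\omega_t$ by (3). The block $b$ of $[\omega_t]$ is an ultraproduct of $m$-blocks of the $\omega_t$. By Lemma 4.9, for most $t$ the relation $r_t$ fails for $v_b$ on a positive part of the corresponding cell. This contradicts Proposition 4.10.

**(F)** Take the blocks $b_i$ of Lemma 4.11, and let $y$ be an atom. Say $v\alpha(r)=y$ on a positive internal subset $Y$ of a $\delta$-cell. Apply Proposition 4.10 to the tuple $(v,y)$. Together with (4), it shows that $y_{b_i}$ is an atom of the tuple $\tilde v$ belonging to $b_i$, for the group $H^{\mathcal U_i}$. So the additive map $y\mapsto(y_{b_i})_i$ has finite image.

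If all $y_{b_i}$ vanish, then $r$ holds for each $v_{b_i}$ almost everywhere on $Y^{\mathcal U_i}$, and so $y=0$. Thus the map is injective.

**(C)** Let $A(t,r)$ be an internal set that agrees almost everywhere with the support of the weak limit, as $t'\to\mathcal U$, of the indicator of $x_{t'}\alpha(r)=x_t\alpha(r)$. We need $x_0$ such that, for all $t$ and $r$,
$$x_0\alpha(r)=x_t\alpha(r)\quad\text{almost everywhere on }A(t,r).\tag{5}$$

First we solve (5) on one block $b$. Let $\tilde x_0$ be a centre of the family $(\tilde x_t)$ for $H$. Let $y$ be the average of $\tilde x_0(n)n^{-1}$ over $n\in N_b$, which is defined because $N$ acts as a $q'$-group. For $\gamma\in G_b$ and $n\in N_b$, put $n^*=\nu(\gamma)\bar\gamma n\bar\gamma^{-1}$. Then
$$(x_t)_b\,\gamma n=\tilde x_t(n^*)\bar\gamma,\qquad y\gamma=\operatorname*{avg}_n\ \tilde x_0(n^*)\bar\gamma\,n^{-1}.$$
So, for each $\alpha$ and each coset $J=\alpha^{-1}(G_b)g$, there are relations $\rho_n$, independent of $t$, with
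$$(x_t)_b\,\alpha(r_Jg^{-1})\,n=\tilde x_t\bar\alpha(\rho_n),\qquad y\,\alpha(r_Jg^{-1})=\operatorname*{avg}_n\ \tilde x_0\bar\alpha(\rho_n)\,n^{-1}.$$

By Proposition 4.10, $x_{t'}\alpha(r)=x_t\alpha(r)$ almost surely implies $\tilde x_{t'}\bar\alpha(\rho_n)=\tilde x_t\bar\alpha(\rho_n)$. There are only finitely many possible relations $\rho_n$, and $\tilde x_0$ is a centre. Hence $\tilde x_t\bar\alpha(\rho_n)=\tilde x_0\bar\alpha(\rho_n)$ almost everywhere on $A(t,r)$. So $y$ solves (5) with $(x_t)_b$ in place of $x_t$. By Proposition 4.10, so does $y_b$.

Next, enumerate countably many instances of (5). Call a set of weights *$m$-good* if some tuple supported on it solves the first $m$ instances, for the corresponding components of the $x_t$, with error probability below $1/m$. This is an internal condition, and every block satisfies it.

By saturation, there is $M$ such that each weight lies in an $m$-good $m'$-block with $m\le m'\le M$. The maximal sets of this kind form an internal partition. By saturation again, there are a tuple $x_0$ and an internal partition into unions of blocks such that, on every part, all errors have probability zero. Proposition 4.10 passes this to each block. By Lemma 4.11, $x_0$ solves the chosen instances.

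Finally, for each $r$ choose countably many indices $t_j$ such that the sets $A(t_j,r)$ cover every $A(t,r)$ up to a null set. Let $x_0$ solve these instances. Given another instance, let $x_0'$ solve it together with the chosen ones. Then $x_0\alpha(r)=x_0'\alpha(r)$ almost everywhere on $A(t,r)$, so $x_0$ solves it too.

**(R)** Apply Lemma 4.11 to $w$. Fix one of its blocks $b$, and work in the corresponding ultrapower $G^{\mathcal U}$. Let $L$ be the stabiliser in $G_b$ of the cluster of $b$. By (Z), (F), Lemma 4.7 and induction, there is a chart $\varepsilon$ with the following properties, on each cell and for each $h$.

- (a) The element $\gamma=\alpha(h)$ lies in $L$ everywhere or almost nowhere. In the first case, the image $n_0$ of $\nu(\gamma)$ in $Q$ and the automorphism $a$ of $Q$ induced by $\bar\gamma$ are constant.
- (b) If $w_b\gamma$ takes some value with positive probability, then it is constant.
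- (c) Property (R) holds in $H^{\mathcal U}$, for every $\eta$, for all eigencomponents of the vectors $w_bn$ with $n\in Q$ under elements of $Q$.

We claim that if (1) holds for $w_b$ on a positive part of $D\times D$, where $D$ is an $\varepsilon$-cell, then $w_b\gamma$ is constant on $D$.

Suppose first that $\gamma\notin L$ almost everywhere. The identity involves the elements $\gamma'\gamma$, $\gamma'$, $\gamma^2$ and $\gamma$. It splits according to right cosets of $L$, by Lemma 4.8 and the decomposition into types. The coset $L\gamma$ contains neither $\gamma^2$ nor $\gamma'\gamma$. So either $w_b=0$, or $w_b\gamma=w_b\gamma'$ with positive probability. Now (b) applies.

Suppose instead that $\gamma\in L$. The automorphism $a$ acts coprimely on $Q$, or on each primary part of $Q$ when $N$ is abelian. So $n_0a$ is conjugate under some $u\in Q$ to $n_1a$, where $a$ fixes $n_1$. Thus $u^{-1}\gamma u$ acts on $W$ as $n_1\bar\gamma$, and $\bar\gamma$ preserves the eigenspaces of $n_1$. The component $w'$ of $w_bu$ with eigenvalue $\eta_1$ satisfies
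$$w'(\bar\gamma'-\bar\gamma)(\eta\eta_1\bar\gamma-1)=0.$$
By (c), each $w'\bar\gamma$ is constant. So $w_b\gamma$ is constant, which proves the claim.

Now enlarge the chart $\delta$ of Lemma 4.11 by the charts that Lemma 4.4 provides for these finitely many $\varepsilon$. Suppose that (1) holds on a positive part of $C\times C$. Let $D,D'$ be $\varepsilon$-cells meeting $C^{\mathcal U}$. By Lemma 4.4 and Proposition 4.10, identity (1) holds for $w_b$ on positive parts of all four products formed from $D$ and $D'$.

By the claim, $x=w_b(\eta\gamma'-\eta\gamma)$ is constant for $(\alpha',\alpha)\in D'\times D$. The two mixed products show that $x$ is fixed by $\eta\gamma$ for some $\alpha\in D$, and by $\eta\gamma'$ for some $\alpha'\in D'$. These two operators generate a $q'$-group, and the average of $x$ over that group is zero. Hence $x=0$.

So, for each $i$, the vector $w_{b_i}\gamma$ is constant on $C^{\mathcal U_i}$. Regard a pair $(\alpha',\alpha)$ as one homomorphism from a free group of twice the rank. Applying Lemma 4.11 to the relation $\gamma'-\gamma$ on each cell within $C\times C$ shows that $w\gamma$ is constant on $C$. ∎

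## 5. Counting the varieties of A-groups

*Proof of Theorem 1.1.* (1) By Lemma 3.3, we may pass to a subsequence of towers $G_t$ of one shape. Let $v_t=1$ in the regular module $k_\ell G_t$, and let $(G,v)$ be a nonprincipal ultraproduct.

Choose an index $i$ as in (T), and a surjection $\alpha\colon F\to G_i$. There is $\alpha'\colon F\to G$ with $\mathrm{Rel}(v,\alpha')\subseteq\mathrm{Rel}(v_i,\alpha)$. The relations $g-1$ show that $\ker\alpha'\le\ker\alpha$. Since $F$ is finite, for most $j$ there is a homomorphism $F\to G_j$ with kernel $\ker\alpha'$. So $G_i$ is a section of $G_j$ for some $j>i$.

(2) Suppose that $\mathsf V_1\supsetneq\mathsf V_2\supsetneq\cdots$ are subvarieties of $\mathsf A_e$. By Proposition 3.4, we can choose finite A-groups $G_t\in\mathsf V_t\setminus\mathsf V_{t+1}$. None of them is a section of a later one, contrary to (1). So every subvariety is defined within $\mathsf A_e$ by finitely many identities. Since $\mathsf A_e$ is finitely based, it is Specht.

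(3) A variety of A-groups is locally finite, so it has a finite exponent $e$ and is generated by its finite members. It therefore lies in $\mathsf A_e$, and it is finitely based by (2). There are only countably many finite sets of identities, and the abelian varieties of finite exponent already give infinitely many examples. ∎
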